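\documentclass[reqno, 12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[a4paper, hmargin=3cm, vmargin=3cm]{geometry}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\ham}{\mathrm{Ham}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cleq}{\preceq}
\newcommand{\mean}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\title[Order selectors and one-sided Hofer norms]{Order selectors on Hamiltonian groups and the vanishing of the one-sided Hofer norms}
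\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the one-sided Hofer norms can vanish identically on the Hamiltonian group of a closed symplectic manifold. This gives a negative answer to the question of their non-degeneracy, left open by McDuff in 2002. Examples exist in every even dimension at least four, and include $S^2\times S^2$ with area ratio $2$ and a one-point blow-up of $\CP^2$. We treat the one-sided norms as the Hamiltonian counterparts of the contact selectors that Allais and Arlove define from a partial order. The non-negative isotopies which force them to vanish are holonomies of a holomorphic family of branched coverings of $\CP^n$. As an application, we show that the Hamiltonian groups of these manifolds carry no non-zero invariant satisfying the usual Hofer bounds of a spectral invariant.
\end{abstract}

\maketitle

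\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. A smooth function $H:[0,1]\times M\to\R$ generates an isotopy $(\varphi_H^t)$ of $M$, and the time-one maps $\varphi_H:=\varphi_H^1$ form the group $\ham(M,\omega)$. We call $H$ normalized if $\int_MH_t\,\omega^n=0$ for all $t$. The Hofer norm of $\varphi\in\ham(M,\omega)$ is
\[\rho(\varphi):=\inf_H\int_0^1\left(\max_M H_t-\min_M H_t\right)\ud t,\]
where $H$ runs over the normalized Hamiltonians with $\varphi_H=\varphi$. It is a fundamental instance of symplectic rigidity that $\rho$ is non-degenerate \cite{Hofer,LM95}.\\

Minimizing the two terms separately, over the same Hamiltonians, gives the \textit{one-sided Hofer norms}
\[\rho^+(\varphi):=\inf_H\int_0^1\max_M H_t\,\ud t\qquad\text{and}\qquad \rho^-(\varphi):=\inf_H\int_0^1-\min_M H_t\,\ud t,\]
which go back to Eliashberg and Polterovich \cite{EP93} (see also \cite[Chapter 2]{Pol01}). They are non-negative, and $\rho^++\rho^-\leq\rho$ is a conjugation invariant pseudo-norm. The basic question about them is whether they are always non-degenerate. McDuff \cite{McDuff} proved that $\rho^++\rho^-$ is non-degenerate in several cases, including $\CP^n$ and weakly exact manifolds. She also showed that it may be strictly smaller than $\rho$, and left its non-degeneracy open in general. To our knowledge the question has remained open since.\\

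In this paper we show that the answer is negative in the strongest possible way. On a family of closed symplectic manifolds, both $\rho^+$ and $\rho^-$ vanish on the \textit{whole} group. We reduce the question to the construction of suitable non-negative loops. We then find these loops in complex projective geometry.

\subsection{Order selectors and the main theorem}\label{se:selectors intro}

In contact geometry, the order of Eliashberg and Polterovich \cite{EP00} produces selectors by comparison with the Reeb flow. One looks for the first time at which the flow lies above a given element, and for the last time at which it lies below. This construction, inspired by \cite{FPR}, was developed by Allais and Arlove \cite{AA} and by Nakamura \cite{Nakamura}. Arlove \cite{Arlove} applies it to Legendrian graphs, derives algebraic properties of the resulting selectors from the order, and uses them to study displaceable sets and loops. The one-sided Hofer norms can be written as analogous selectors for Hamiltonian diffeomorphisms.\\

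The mean value of a Hamiltonian $H$, normalized or not, is
\[\mean{H}:=\frac{\int_0^1\int_MH_t\,\omega^n\,\ud t}{\int_M\omega^n}.\]
On the group $\hG:=\ham(M,\omega)\times\R$ we set
\[(\varphi,a)\cleq(\psi,b)\quad\text{if}\quad \psi\varphi^{-1}=\varphi_H\ \text{ for some } H\geq0 \text{ with }\mean{H}=b-a.\]
This is always a bi-invariant partial order. The role of the Reeb flow is played by the central subgroup $r^t:=(\id,t)$, which corresponds to the constant Hamiltonians. The \textit{order selectors} of $x\in\hG$ are
\begin{equation}\label{eq:selectors}
c_+(x):=\inf\{t\in\R\ |\ x\cleq r^t\}\qquad\text{and}\qquad c_-(x):=\sup\{t\in\R\ |\ r^t\cleq x\}.
\end{equation}
We check in Section \ref{se:selectors} that $c_\pm(\varphi,a)=a\pm\rho^\pm(\varphi)$.\\

In the contact setting, orderability forces the selectors to be non-degenerate: if both vanish on an element, the underlying contactomorphism is the identity (\cite[Theorem 1.2]{AA}, \cite{Nakamura}, see also \cite[Theorem 1.1]{Arlove}). The question above asks whether the same holds on $\hG$. Our main result is that it does not.

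\begin{thm}\label{thm:main}
Let $X$ be a compact connected Riemann surface of genus $g$, and let $n\geq2$ and $d\geq 2g+n+1$ be integers. There exist a holomorphic $\CP^{n-1}$-bundle $M\to X$ and a K\"ahler form $\omega$ on $M$ such that:
\begin{enumerate}[1.]
\item the class $[\omega]$ is integral, the lines in the fibers have area $1$, and $\int_M\omega^n=d$
\item for every closed connected symplectic manifold $(N,\omega_N)$, possibly a point,
\[\rho^+\equiv\rho^-\equiv0\quad\text{on }\ham(M\times N,\omega\oplus\omega_N).\]
\end{enumerate}
\end{thm}

In dimension four these manifolds are familiar. We write $\Sigma_g$ for the closed oriented surface of genus $g$.

\begin{cor}\label{cor:dim4}
The one-sided Hofer norms vanish identically on the Hamiltonian groups of:
\begin{enumerate}[1.]
\item the product $\Sigma_g\times S^2$ in which $\Sigma_g$ has area $k$ and $S^2$ has area $1$, for all integers $g\geq0$ and $k\geq g+2$
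\item the one-point blow-up of $\CP^2$ in which the line has area $k+1$ and the exceptional divisor has area $k$, for all integers $k\geq1$.
\end{enumerate}
\end{cor}

\begin{exs}\
\begin{enumerate}[1.]
\item The simplest cases are $S^2\times S^2$ with area ratio $2$, and the blow-up of $\CP^2$ whose exceptional divisor has half the area of the line. Dimension four is optimal, because McDuff's non-degeneracy results cover all closed surfaces.
\item The factor $N$ in Theorem \ref{thm:main} is arbitrary. Hence every closed connected symplectic manifold is a factor of an example. In particular, in dimension at least six there are examples whose symplectic class is not proportional to a rational class.
\end{enumerate}
\end{exs}

We do not know whether the conclusion of Corollary \ref{cor:dim4} holds for $S^2\times S^2$ when the area ratio is larger than $1$ and is not an integer.

\subsection{A vanishing criterion}\label{se:criterion intro}

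Theorem \ref{thm:main} is deduced from a general statement about fibrations over the sphere. If $p:P\to S^2$ is a fiber bundle and $\Omega$ is a $2$-form on $P$, we call a tangent vector \textit{$\Omega$-horizontal} if it is $\Omega$-orthogonal to the fiber.

\begin{thm}\label{thm:criterion}
Let $p:P\to S^2$ be a smooth fiber bundle with closed connected fibers of dimension $2n$, let $z_0\in S^2$ and $M:=p^{-1}(z_0)$. Let $\Omega_0,\Omega_1$ be closed $2$-forms on $P$, and put $\Omega_\eps:=(1-\eps)\Omega_0+\eps\Omega_1$. Assume that:
\begin{enumerate}[1.]
\item for all $\eps\in(0,1]$, the form $\Omega_\eps$ is symplectic and restricts to a symplectic form on every fiber
\item the restrictions of $\Omega_0$ and $\Omega_1$ to $M$ are cohomologous
\item $\int_P\Omega_0^{n+1}=0$
\item there is a loop $\ell:[0,1]\to S^2$ based at $z_0$, going once around a round circle, and a smooth lift $\gamma:[0,1]\to P$ of $\ell$ with $\gamma(0)\neq\gamma(1)$ such that, for all $t$, the form $\Omega_0$ is non-degenerate on the fiber at $\gamma(t)$ and $\dot\gamma(t)$ is $\Omega_0$-horizontal.
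\end{enumerate}
Then $\rho^+\equiv\rho^-\equiv0$ on $\ham(M\times N,\Omega_1|_M\oplus\omega_N)$ for every closed connected symplectic manifold $(N,\omega_N)$, possibly a point.
\end{thm}

The first three conditions provide non-negative Hamiltonian loops with arbitrarily small mean value. This uses the relation between Hofer length and the volume of symplectic fibrations, which is due to Polterovich \cite{Pol96,Pol01} and underlies \cite{McDuff}. These three conditions also hold for a product, where the loops are constant. The fourth one guarantees that the loops displace a fixed open set.\\

The new ingredient is a fibration satisfying all four conditions. We construct a holomorphic family of branched coverings of $\CP^n$, parametrized by $\CP^1$, in which \textit{every} covering space is smooth although the branch locus moves. The form $\Omega_0$ is pulled back from $\CP^n$, so it has zero volume, and its holonomy permutes the sheets of the covering.

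\subsection{Applications to the geometry of $\ham(M,\omega)$}\label{se:applications}

When the one-sided norms vanish, the order on $\hG$ only remembers the mean value.

\begin{cor}\label{cor:order}
Let $(M,\omega)$ be one of the manifolds on whose Hamiltonian group $\rho^\pm$ vanish by Theorem \ref{thm:main}.
\begin{enumerate}[1.]
\item Two distinct elements of $\hG$ satisfy $(\varphi,a)\cleq(\psi,b)$ if and only if $a<b$.
\item For every $\varphi\in\ham(M,\omega)$ and $\eps>0$, some loop in $\ham(M,\omega)$ based at the identity passes through $\varphi$ and is generated by a Hamiltonian $H\geq0$ with $\mean{H}\leq\eps$.
\item Let $c:\ham(M,\omega)\to\R$ be any map such that
\[\int_0^1\min_MH_t\,\ud t\leq c(\varphi_H)\leq\int_0^1\max_MH_t\,\ud t\]
for every normalized $H$. Then $c\equiv0$.
\end{enumerate}
\end{cor}

Up to sign and scaling, the inequalities in the third point hold on the universal cover of $\ham(M,\omega)$ for the spectral invariant of the unit and for the Calabi quasimorphisms of Entov and Polterovich \cite{EnP}. Ostrover \cite{Ostrover} showed that the Calabi quasimorphisms he constructed for non-monotone forms on $S^2\times S^2$ do not descend to $\ham$. For the manifolds above, no non-zero invariant with these bounds descends, however it is constructed.

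\begin{rem}
There is no conflict with the non-degeneracy of Oh's spectral norm \cite{Oh}. That norm bounds from below the sum of the two one-sided lengths of two \textit{homotopic} paths. It follows that, for $\varphi\neq\id$ and $\eps$ small, the loops in Corollary \ref{cor:order} are not contractible. We do not use this fact, and no holomorphic curve invariant enters the proof of Theorem \ref{thm:main}.
\end{rem}

\subsection*{Organization of the paper}
Section \ref{se:prelim} fixes conventions and states the results we quote. In Section \ref{se:selectors} we establish the properties of the order selectors and relate them to displacement. Theorem \ref{thm:criterion} is proved in Section \ref{se:proof criterion}, and Theorem \ref{thm:main} in Section \ref{se:proof main}. The two corollaries are proved in Section \ref{se:proof cor}.

\section{Preliminaries}\label{se:prelim}

The Hamiltonian vector field of $H_t$ is defined by $\iota_{X_{H_t}}\omega=\ud H_t$. The opposite convention only exchanges $\rho^+$ and $\rho^-$. If $\chi$ is a symplectomorphism, the isotopies $(\varphi_H^t\varphi_K^t)$, $((\varphi_H^t)^{-1})$ and $(\chi^{-1}\varphi_H^t\chi)$ are generated respectively by
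\begin{equation}\label{eq:formulas}
H_t+K_t\circ(\varphi_H^t)^{-1},\qquad -H_t\circ\varphi_H^t,\qquad H_t\circ\chi.
\end{equation}
Their mean values are $\mean{H}+\mean{K}$, $-\mean{H}$ and $\mean{H}$. The last formula also applies to a symplectomorphism between two different symplectic manifolds. We write $[f,g]:=fgf^{-1}g^{-1}$, and say that $h$ displaces a set $B$ if $h(B)\cap B=\emptyset$.\\

Let $p:P\to S^2$ be a fiber bundle with closed fibers and $\Omega$ a closed $2$-form on $P$. At a point where $\Omega$ is non-degenerate on the fiber, the $\Omega$-horizontal vectors form a complement to the tangent space of the fiber, and this complement depends smoothly on the point and on $\Omega$. If $\Omega$ is non-degenerate on all fibers, it therefore defines a connection. Since $\Omega$ is closed, parallel transport preserves the restrictions of $\Omega$ to the fibers.\\

We quote three results.
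\begin{enumerate}[1.]
\item (Banyaga \cite{Banyaga}) The Hamiltonian group of a closed connected symplectic manifold is simple.
\item (\cite[Proposition 1.2.13]{Lazarsfeld}) The pullback of an ample line bundle by a finite morphism of projective manifolds is ample. In particular its first Chern class contains a K\"ahler form.
\item (Lalonde--McDuff \cite{LM96}) Two cohomologous symplectic forms on an $S^2$-bundle over a closed oriented surface are diffeomorphic.
\end{enumerate}
The third one is only used to identify the manifolds in Corollary \ref{cor:dim4}.

\section{Properties of the order selectors}\label{se:selectors}

In this section $(M,\omega)$ is any closed connected symplectic manifold.

\begin{prop}\label{prop:selectors}
The relation $\cleq$ is a bi-invariant partial order on $\hG$. For all $x,y\in\hG$, $\varphi\in\ham(M,\omega)$ and $a\in\R$:
\begin{enumerate}[1.]
\item (normalization) $c_\pm(\varphi,a)=a\pm\rho^\pm(\varphi)$
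\item (triangle inequalities) $c_+(xy)\leq c_+(x)+c_+(y)$ and $c_-(xy)\geq c_-(x)+c_-(y)$
\item (duality) $c_+(x)=-c_-(x^{-1})$
\item (conjugation invariance) $c_\pm(yxy^{-1})=c_\pm(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:formulas}, the pairs $(\varphi_H,\mean{H})$ with $H\geq0$ form a conjugation invariant submonoid of $\hG$. So $\cleq$ is reflexive, transitive and bi-invariant. It is antisymmetric because a non-negative Hamiltonian with mean value $0$ vanishes.

To prove the first property, we claim that
\begin{equation}\label{eq:rho}
\rho^-(\varphi)=\inf\{\mean{H}\ |\ H\geq0,\ \varphi_H=\varphi\}\qquad\text{and}\qquad\rho^+(\varphi)=\rho^-(\varphi^{-1}).
\end{equation}
If $H\geq0$, subtracting from $H_t$ its average over $M$ gives a normalized Hamiltonian $F$ with the same flow and $\int_0^1-\min F_t\,\ud t\leq\mean{H}$. Conversely, let $F$ be normalized and $\delta>0$. Choose a smooth function $m(t)$ with $0\leq m(t)+\min F_t\leq\delta$. Then $H:=F+m$ is non-negative, has the same flow, and $\mean{H}\leq\int_0^1-\min F_t\,\ud t+\delta$. This gives the first equality. The second follows from the formula for the inverse in \eqref{eq:formulas}.

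Now $r^t\cleq(\varphi,a)$ means that $\varphi=\varphi_H$ for some $H\geq0$ with $t=a-\mean{H}$. Likewise $(\varphi,a)\cleq r^t$ means that $\varphi^{-1}=\varphi_H$ for some $H\geq0$ with $t=a+\mean{H}$. So \eqref{eq:rho} gives the first property.

The other three follow from bi-invariance and the centrality of $r^t$. Indeed, $x\cleq r^s$ and $y\cleq r^t$ imply $xy\cleq r^{s+t}$. Moreover $x\cleq r^t$ is equivalent both to $r^{-t}\cleq x^{-1}$ and to $yxy^{-1}\cleq r^t$. The same statements hold with the order reversed.
\end{proof}

By Proposition \ref{prop:selectors} and \eqref{eq:rho}, the formula
\[\nu(\varphi):=c_+(\varphi,0)-c_-(\varphi,0)=\rho^+(\varphi)+\rho^-(\varphi)=\rho^-(\varphi^{-1})+\rho^-(\varphi)\]
defines a conjugation invariant pseudo-norm on $\ham(M,\omega)$. The next lemma is the commutator argument of Eliashberg and Polterovich \cite{EP93}. It plays the role that the vanishing property of displaceable sets plays in \cite{Arlove}.

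\begin{lem}\label{lem:displacement}
Let $B\subset M$ be a non-empty open set. Suppose that $B$ is displaced by elements $h\in\ham(M,\omega)$ with $\nu(h)$ arbitrarily small. Then $\rho^+\equiv\rho^-\equiv0$.
\end{lem}

\begin{proof}
Fix two non-commuting Hamiltonian diffeomorphisms $f,g$ supported in $B$, and let $h$ displace $B$. We have $[g,h]=g\cdot(hg^{-1}h^{-1})$. The second factor is supported in $h(B)$, so it commutes with $f$ and $g$. Hence $[f,[g,h]]=[f,g]$.

Conjugation invariance, symmetry and the triangle inequality give $\nu([u,v])\leq2\nu(v)$ for all $u,v$. Therefore
\[\nu([f,g])\leq2\nu([g,h])\leq4\nu(h),\]
and so $\nu([f,g])=0$. The zero set of $\nu$ is thus a non-trivial normal subgroup of $\ham(M,\omega)$. By Banyaga's theorem it is the whole group. We conclude because $\rho^\pm\geq0$.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}\label{se:proof criterion}

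\subsection{Holonomy and non-negative isotopies}

Let $p:P\to S^2$ and $M=p^{-1}(z_0)$ be as in Theorem \ref{thm:criterion}. Let $\Omega$ be a symplectic form on $P$ which is symplectic on every fiber, and put $\omega:=\Omega|_M$. We orient $P$ by $\Omega^{n+1}$, the fibers by $\Omega^n$, and $S^2$ so that $P$ has locally the product orientation. The following lemma is a form of the classical relation between curvature and Hofer length (see \cite[Chapter 9]{Pol01} and \cite{McDuff}). We include the proof.

\begin{lem}\label{lem:holonomy}
Let $D\subset S^2$ be a closed round disc with $z_0\in\partial D$, and let $h:M\to M$ be the parallel transport along the oriented boundary of $D$. Then $h=\varphi_H$ for a Hamiltonian $H\geq0$ on $(M,\omega)$ with
\[\mean{H}=\frac{\int_{p^{-1}(D)}\Omega^{n+1}}{(n+1)\int_M\omega^n}.\]
\end{lem}

\begin{proof}
Identify $D$ with a Euclidean disc, preserving orientation, and let $\ell:[0,1]\to\partial D$ be the positive parametrization of constant speed based at $z_0$. Put
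\[u(s,t):=z_0+s(\ell(t)-z_0),\qquad (s,t)\in[0,1]^2.\]
Each $u(s,\cdot)$ is a loop based at $z_0$. The map $u$ restricts to an orientation preserving diffeomorphism from $(0,1)^2$ onto the interior of $D$.

Let $\Psi(s,t,x)\in P$ be the parallel transport of $x\in M$ along $u(s,\cdot)$ from time $0$ to time $t$, and set $h_s(x):=\Psi(s,1,x)$. Then $(h_s)$ is an isotopy of $M$ from $\id$ to $h$. Since parallel transport is symplectic and $\partial_t\Psi$ is horizontal,
\[\Psi^*\Omega=\omega+\beta\wedge\ud s+k\,\ud s\wedge\ud t,\]
where $\beta=\beta_{s,t}$ is a family of $1$-forms on $M$ and $k=k_{s,t}$ is a family of functions on $M$. As $\Psi(s,0,x)=x$, we have $\beta_{s,0}=0$. The $\ud s\wedge\ud t$-component of the equation $\ud\Psi^*\Omega=0$ reads $\partial_t\beta+\ud_Mk=0$. Therefore
\[\beta_{s,1}=-\ud_MF_s,\qquad\text{where } F_s:=\int_0^1k_{s,t}\,\ud t.\]
Evaluating $\Psi^*\Omega$ at $t=1$ on $\partial_s$ and on a vector $v\in TM$ gives
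\[\omega(\partial_sh_s,\ud h_s(v))=-\beta_{s,1}(v)=\ud F_s(v).\]
So the isotopy $(h_s)$ is generated by $H_s:=F_s\circ h_s^{-1}$.

Finally,
\[\Psi^*\Omega^{n+1}=(n+1)\,k\ \ud s\wedge\ud t\wedge\omega^n,\]
and $\Psi$ is an orientation preserving diffeomorphism from $(0,1)^2\times M$ onto the part of $P$ lying over the interior of $D$. Hence $k\geq0$, so $H\geq0$. Integrating the last identity gives the value of $\mean{H}$, because $h_s$ preserves $\omega^n$.
\end{proof}

\subsection{Displacing a fixed open set}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Write $\omega_\eps:=\Omega_\eps|_M$ for $\eps\in[0,1]$. For $\eps>0$, let $h_\eps:M\to M$ be the parallel transport along $\ell$ for the connection defined by $\Omega_\eps$. The orientations defined by $\Omega_\eps$ do not depend on $\eps\in(0,1]$.

\textbf{First step:} We bound the selectors of $h_\eps$. The circle $\ell$ cuts $S^2$ into two round discs, which induce opposite orientations on it. Lemma \ref{lem:holonomy}, applied to both discs, shows that $h_\eps$ and $h_\eps^{-1}$ are generated on $(M,\omega_\eps)$ by non-negative Hamiltonians whose mean values add up to
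\[v(\eps):=\frac{\int_P\Omega_\eps^{n+1}}{(n+1)\int_M\omega_\eps^n}.\]
The denominator is a positive constant by the second hypothesis. The numerator tends to $0$ with $\eps$ by the third one. Thus $v(\eps)\to0$ as $\eps\to0$.

\textbf{Second step:} We show that $h_\eps$ displaces a fixed neighborhood of $y:=\gamma(0)$. Let $P^\circ\subset P$ be the open set of points at which $\Omega_0$ is non-degenerate on the fiber. On $P^\circ$ the form $\Omega_\eps$ is non-degenerate on the fibers for \textit{all} $\eps\in[0,1]$. So the equation of $\Omega_\eps$-horizontal lifts of $\ell$ is, on $P^\circ$, an ordinary differential equation depending smoothly on $\eps\in[0,1]$. By the fourth hypothesis, $\gamma$ is a solution for $\eps=0$ and is contained in $P^\circ$.

Choose disjoint neighborhoods $V_0$ of $y$ and $V_1$ of $\gamma(1)$ in $M$. Solutions depend continuously on the initial point and on the parameter. Hence there are $\eps_0\in(0,1]$ and an open neighborhood $V\subset V_0$ of $y$ such that $h_\eps(V)\subset V_1$ for all $\eps\in(0,\eps_0]$. For these $\eps$, the map $h_\eps$ displaces $V$.

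\textbf{Third step:} We transport everything to the fixed symplectic manifold $(M,\omega_1)$, keeping control near $y$. By the second hypothesis $\omega_1-\omega_0=\ud\lambda$ for some $1$-form $\lambda$. After subtracting an exact form we may assume $\lambda_y=0$. For $\eps\in(0,1]$ define a vector field $Z_\eps$ on $M$ by $\iota_{Z_\eps}\omega_\eps=-\lambda$, and let $(\chi_\eps)_{\eps\in(0,1]}$ be the isotopy with
\[\chi_1=\id\qquad\text{and}\qquad\partial_\eps\chi_\eps=Z_\eps\circ\chi_\eps.\]
Since $\partial_\eps\omega_\eps=\ud\lambda$, Moser's computation gives $\chi_\eps^*\omega_\eps=\omega_1$.

On the neighborhood $M\cap P^\circ$ of $y$, the same formula defines $Z_\eps$ smoothly for all $\eps\in[0,1]$, and $Z_\eps(y)=0$. The constant path at $y$ is therefore a solution on the compact interval $[0,1]$. By continuous dependence on the initial point, there is an open neighborhood $B$ of $y$ such that $\chi_\eps(B)\subset V$ for all $\eps\in(0,1]$.

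\textbf{Fourth step:} For $\eps\in(0,\eps_0]$ put $g_\eps:=\chi_\eps^{-1}h_\eps\chi_\eps$. By the second and third steps, $g_\eps$ displaces $B$. By the first step and \eqref{eq:formulas}, the maps $g_\eps$ and $g_\eps^{-1}$ are generated on $(M,\omega_1)$ by non-negative Hamiltonians whose mean values add up to $v(\eps)$.

Pulling these Hamiltonians back to $M\times N$ changes neither their sign nor their mean values. So \eqref{eq:rho} gives
\[\nu(g_\eps\times\id_N)\leq v(\eps)\quad\text{in }\ham(M\times N,\omega_1\oplus\omega_N).\]
As $g_\eps\times\id_N$ displaces the fixed open set $B\times N$ and $v(\eps)\to0$, Lemma \ref{lem:displacement} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{se:proof main}

In this section $X$, $g$, $n$ and $d$ are as in Theorem \ref{thm:main}. We identify $S^2$ with $\CP^1$ and denote its points by $z=[s:t]$.

\subsection{A family of branched coverings}

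Fix a holomorphic line bundle $\mathcal{A}$ of degree $d$ on $X$. Given sections $m_0,\dots,m_{n+1}$ of $\mathcal{A}$, define sections of $\mathcal{A}\boxtimes\mathcal{O}(1)$ on $X\times\CP^1$ by
\begin{equation}\label{eq:f}
f_i(x,[s:t]):=s\,m_i(x)+t\,m_{i+1}(x),\qquad 0\leq i\leq n.
\end{equation}

\begin{lem}\label{lem:sections}
One can choose holomorphic sections $m_0,\dots,m_{n+1}$ so that:
\begin{enumerate}[1.]
\item the sections $f_0,\dots,f_n$ have no common zero on $X\times\CP^1$
\item for every $z\in\CP^1$, the sections $f_0(\cdot,z),\dots,f_n(\cdot,z)$ of $\mathcal{A}$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Since $d\geq2g$, the bundle $\mathcal{A}$ has no base point, so it has two sections without common zero. By Riemann--Roch, $h^0(\mathcal{A})=d-g+1\geq n+2$. We can thus find linearly independent sections $m_0,\dots,m_{n+1}$ without common zero. They define a holomorphic map $m:X\to\CP^{n+1}$.

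For each $z=[s:t]$, the $n+1$ linear forms $s\,u_i+t\,u_{i+1}$ on $\C^{n+2}$, $0\leq i\leq n$, are linearly independent. This has two consequences. First, the second property holds for any linearly independent choice of the $m_i$. Second, these forms vanish at a single point $\Gamma(z)\in\CP^{n+1}$, and the first property says that $m(x)\neq\Gamma(z)$ for all $(x,z)$.

For fixed $(x,z)$, the condition $T(m(x))=\Gamma(z)$ on $T\in\mathrm{GL}(n+2,\C)$ has complex codimension $n+1\geq3$. The pairs $(x,z)$ form a complex surface. Hence a generic $T$ satisfies this condition for no pair $(x,z)$, and we replace $(m_0,\dots,m_{n+1})$ by its image under such a $T$.
\end{proof}

\begin{rem}
For $X=\CP^1$, $n=2$ and $d=3$, one may take $(m_0,m_1,m_2,m_3)=(x,1,x^3,2x^2)$ in an affine coordinate $x$. Indeed, the points $\Gamma(z)$ satisfy $u_0u_2=u_1^2$ and $u_1u_3=u_2^2$. At $x=\infty$ the second equation fails, and at a finite $x$ the two equations would give $x^4=1$ and $x^4=2$.
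\end{rem}

Fix sections as in Lemma \ref{lem:sections} and consider
\[P:=\left\{(x,z,w)\in X\times\CP^1\times\CP^n\ \left|\ \sum_{i=0}^nw_if_i(x,z)=0\right.\right\}.\]
We denote its projections by $p:P\to\CP^1$ and $\pi:P\to\CP^n$, and we put $M_z:=p^{-1}(z)$.

\begin{lem}\label{lem:family}
The space $P$ is a projective manifold of complex dimension $n+1$, and:
\begin{enumerate}[1.]
\item $p$ is a smooth fiber bundle, and every fiber $M_z$ is a holomorphic $\CP^{n-1}$-bundle over $X$
\item the morphism $q:=(\pi,p):P\to\CP^n\times\CP^1$ is finite, and $\pi|_{M_z}:M_z\to\CP^n$ has degree $d$ for every $z$.
\end{enumerate}
\end{lem}

\begin{proof}
By the first property in Lemma \ref{lem:sections}, the equation of $P$ cuts out a hyperplane of $\CP^n$ over each point of $X\times\CP^1$. So $P$ is a holomorphic $\CP^{n-1}$-bundle over $X\times\CP^1$. This proves that $P$ is smooth, and it proves the first point.

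The fiber of $q$ over $(w,z)$ is the zero set of the section $\sum_i w_if_i(\cdot,z)$ of $\mathcal{A}$. This section is non-zero by the second property in Lemma \ref{lem:sections}, so it has exactly $d$ zeros counted with multiplicity. A proper morphism with finite fibers is finite, which proves the second point.
\end{proof}

\subsection{Monodromy}

Let $\omega_{\mathrm{FS}}$ be the Fubini--Study form on $\CP^n$ giving area $1$ to a line, and set $\Omega_0:=\pi^*\omega_{\mathrm{FS}}$.

\begin{lem}\label{lem:monodromy}
The form $\Omega_0$ satisfies the fourth hypothesis of Theorem \ref{thm:criterion} for some base point $z_0\in\CP^1$.
\end{lem}

\begin{proof}
For $w\in\C^{n+1}\setminus\{0\}$ consider the two sections
\[\sigma_0:=\sum_{i=0}^nw_im_i\qquad\text{and}\qquad\sigma_1:=\sum_{i=0}^nw_im_{i+1}\]
of $\mathcal{A}$. By the first property in Lemma \ref{lem:sections}, the vectors $(m_0,\dots,m_n)(x)$ and $(m_1,\dots,m_{n+1})(x)$ are linearly independent for each $x\in X$. So the condition $\sigma_0(x)=\sigma_1(x)=0$ on $w$ has complex codimension $2$. As $X$ is a curve, we can fix $w$ such that $\sigma_0$ and $\sigma_1$ have no common zero. We also write $w$ for the corresponding point of $\CP^n$. Then
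\[\theta:=[\sigma_1:-\sigma_0]:X\to\CP^1\]
is a holomorphic map of degree $d$, and by \eqref{eq:f}
\[\pi^{-1}(w)=\{(x,\theta(x),w)\ |\ x\in X\}.\]

Let $x$ be a regular point of $\theta$ and write $\theta(x)=[s:t]$. Then $x$ is a simple zero of $s\sigma_0+t\sigma_1$. By the implicit function theorem, $q$ is a local biholomorphism at $(x,\theta(x),w)$. At this point $\Omega_0$ is therefore non-degenerate on the fiber of $p$. Moreover the tangent vectors to the curve $\pi^{-1}(w)$ lie in $\ker\ud\pi$, so they are $\Omega_0$-horizontal.

Since $2g-2+2d>0$, the Riemann--Hurwitz formula shows that $\theta$ has a critical point. In suitable local coordinates near it, $\theta$ is $\zeta\mapsto\zeta^j$ with $j\geq2$. Let $\ell$ go once around a small round circle centered at the corresponding critical value, and let $z_0:=\ell(0)$. Then $\ell$ avoids all critical values of $\theta$, and it has a lift $x:[0,1]\to X$ with $x(0)\neq x(1)$. The path $\gamma(\tau):=(x(\tau),\ell(\tau),w)$ has the required properties.
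\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L\in H^2(P;\R)$ and $S\in H^2(P;\R)$ be the pullbacks of the hyperplane classes of $\CP^n$ and $\CP^1$, so that $[\Omega_0]=L$. The bundle $\mathcal{O}(1,1)$ is ample on $\CP^n\times\CP^1$ and $q$ is finite. Hence the class $L+S$ contains a K\"ahler form $\Omega_1$. Take $z_0$ as in Lemma \ref{lem:monodromy}, and put $M:=M_{z_0}$ and $\omega:=\Omega_1|_M$. We check the hypotheses of Theorem \ref{thm:criterion}.
\begin{enumerate}[1.]
\item The form $\Omega_0$ is a closed non-negative $(1,1)$-form. So $\Omega_\eps=(1-\eps)\Omega_0+\eps\Omega_1$ is K\"ahler for all $\eps\in(0,1]$. It is then symplectic on $P$ and on every complex submanifold, in particular on the fibers of $p$.
\item The class $S$ restricts to $0$ on $M$, so $[\Omega_0|_M]=L|_M=[\Omega_1|_M]$.
\item We have $\Omega_0^{n+1}=\pi^*(\omega_{\mathrm{FS}}^{n+1})=0$.
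\item This is Lemma \ref{lem:monodromy}.
\end{enumerate}
Theorem \ref{thm:criterion} now gives the second point of Theorem \ref{thm:main}.

For the first point, $[\omega]=L|_M$ is integral. The map $\pi$ sends each fiber of $M\to X$ linearly onto a hyperplane of $\CP^n$, so the lines in these fibers have area $1$. Finally $\int_M\omega^n=\deg(\pi|_M)=d$ by Lemma \ref{lem:family}.
\end{proof}

\section{Proofs of Corollary \ref{cor:dim4} and Corollary \ref{cor:order}}\label{se:proof cor}

\begin{proof}[Proof of Corollary \ref{cor:dim4}]
Apply Theorem \ref{thm:main} with $n=2$, so that $M$ is an $S^2$-bundle over $\Sigma_g$. We identify $H_2(M;\Z)\cong\Z^2$ with $H^2(M;\Z)$ by Poincar\'e duality. Let $F$ be the class of a fiber and $L:=[\omega]$. We have
\[F^2=0,\qquad L\cdot F=1,\qquad L^2=d.\]
So $F$ and $L$ form a basis, and the intersection form is even if and only if $d$ is even. This parity distinguishes the trivial $S^2$-bundle over $\Sigma_g$ from the non-trivial one.

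Take $d=2k$ with $k\geq g+2$, so that $d\geq2g+3$. The bundle is trivial. Let $C$ be the class of $\Sigma_g\times\{\mathrm{pt}\}$, oriented so that $C\cdot F=1$. The relations above give $L=C+kF$. This is the class of the product form in which $\Sigma_g$ has area $k$ and $S^2$ has area $1$.

Take now $g=0$ and $d=2k+1$ with $k\geq1$. Then $M$ is diffeomorphic to the one-point blow-up of $\CP^2$, with $F=A-E$, where $A$ and $E$ are the classes of the line and of the exceptional divisor. Writing $L=\alpha A-\beta E$, we get $\alpha-\beta=1$ and $\alpha^2-\beta^2=2k+1$. So $\alpha=k+1$ and $\beta=k$.

In both cases $\omega$ is cohomologous to the standard form in the statement. By the theorem of Lalonde and McDuff, the two forms are diffeomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]\
\begin{enumerate}[1.]
\item If $(\varphi,a)\cleq(\psi,b)$ then $a\leq b$. In case of equality the non-negative Hamiltonian vanishes, so the two elements coincide. Conversely, suppose $a<b$. Since $\rho^-(\psi\varphi^{-1})=0$, formula \eqref{eq:rho} provides $H\geq0$ with $\varphi_H=\psi\varphi^{-1}$ and $\mean{H}\leq b-a$. Adding a non-negative constant to $H$, we get $\mean{H}=b-a$.
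\item By \eqref{eq:rho} there are $H,K\geq0$ with $\varphi_H=\varphi$, $\varphi_K=\varphi^{-1}$ and $\mean{H},\mean{K}\leq\eps/2$. Concatenate the paths $(\varphi_H^t)$ and $(\varphi_K^t\varphi)$, after reparametrizing them monotonically so that they are constant near their endpoints. The resulting loop passes through $\varphi$, and its Hamiltonian is non-negative with mean value $\mean{H}+\mean{K}\leq\eps$.
\item Optimizing each of the two inequalities over $H$ gives $-\rho^-\leq c\leq\rho^+$. \qedhere
\end{enumerate}
\end{proof}

\end{document}
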